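\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,times}
\usepackage{enumitem}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{defi}[Theorem]{Definition}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\adj}{adj}

\newcommand{\op}[1]{{\mathcal O}_{\mathbb{P}^{#1}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
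\newcommand{\sExt}{\mathcal{E}xt}

\begin{document}

\title[The number of moduli components for rank 2 bundles]{The number of moduli components for stable rank 2 bundles on the projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine, up to a logarithmic factor in the exponent, how many irreducible components the moduli space of stable rank 2 bundles on $\PP^3$ has. For both parities of the determinant and every large admissible value $n$ of the second Chern class, this number lies between $2^{cn^2}$ and $2^{Cn^2\log n}$, where $c$ and $C$ are positive constants. The lower bound is already reached by components whose general points all have the same spectrum and minimal monads with the same terms. These components are indexed by bipartite graphs, and they are obtained from sheaves on a quadric surface of multiplicity four.
\end{abstract}

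\maketitle

\tableofcontents

\section{Introduction}

Let $\cB(e,n)$ be the moduli space of stable rank 2 bundles on the complex projective space $\PP^3$ with $c_1=e\in\{0,-1\}$ and $c_2=n$. It is nonempty exactly when $n\ge1$ and $en$ is even \cite{H78}; we call such values of $n$ \emph{admissible}. Finding the irreducible components of $\cB(e,n)$ has been a basic problem of the subject since the 1970s. In the program that Fontes and Jardim \cite{FJ} formulated after Hartshorne and Rao \cite{HR91}, it is the last of three tasks:
\begin{enumerate}
\item list the spectra, in the sense of Barth and Elencwajg \cite{BE78};
\item list the minimal Horrocks monads \cite{Ho64,BH78} for each spectrum;
\item find the irreducible components formed by the bundles with these monads.
\end{enumerate}

Write $\nu(e,n)$ for the number of irreducible components of $\cB(e,n)$. For small $n$ the literature contains the following values and estimates:
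\begin{itemize}
\item $\nu(0,n)=1,1,2,2,3$ for $n=1,\dots,5$, see \cite{H78,ES81,C83,AJTT};
\item $\nu(-1,2)=1$ and $\nu(-1,4)=2$, see \cite{HS81,BM85};
\item $\nu(-1,6)\ge4$ and $\nu(-1,8)\ge4$ by \cite{FJ}, and new components of $\cB(-1,10)$ are found in \cite{FJ26}.
\end{itemize}
For large $n$, the information comes from explicit series of components:
\begin{itemize}
\item Ein \cite{Ein88} proved that the generalized null correlation bundles fill components, and deduced that the number of components is unbounded; see also \cite{R84,KTT};
\item further infinite series were constructed in \cite{AJTT,TTV,FS26}.
\end{itemize}
Each of these series depends on a few integer parameters, and contributes at most polynomially many components to a given $\cB(e,n)$. For Hilbert schemes of smooth space curves, Ellia, Hirschowitz and Mezzetti \cite{EHM} showed that the number of components has no polynomial bound. We know of no published result of that kind for $\cB(e,n)$.

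The goal of this paper is to find the order of growth of $\nu(e,n)$. We prove in Theorem \ref{main} that there are constants $c,C>0$ such that
\begin{equation}\label{intro}
2^{cn^2}\ \le\ \nu(e,n)\ \le\ 2^{Cn^2\log n}
\end{equation}
for $e=0,-1$ and \emph{every} large admissible $n$. We also show that the first two steps of the program are very far from determining the third: by Theorem \ref{lower}, there are $2^{cn^2}$ components whose general points share one spectrum and have minimal monads with the same terms. We do not know whether the logarithm in display \eqref{intro} can be removed.

The paper is arranged as follows. In Section \ref{sec:monads} we attach a stable rank 2 bundle $\cE$ to a Cohen--Macaulay sheaf $\cN$ on a surface, provided that $\cN$ is locally generated by two elements, and by one element away from a curve. When the degree of the surface is fixed, $c_2(\cE)$ grows only linearly with the regularity of $\cN$ and of its dual. The monads we use generalize those of Rao \cite{R84} and Ein \cite{Ein88}, which correspond to the structure sheaf of a surface. In Section \ref{sec:def} we prove that every deformation of $\cE$ over $\CC[[t]]$ induces a deformation of $\cN$.

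Section \ref{sec:quadric} provides the sheaves. We take $N$ lines in each ruling of a smooth quadric $Q$, and construct sheaves on $4Q$ for which one of two local structures can be chosen freely at each of the $N^2$ intersection points. Neither structure can be destroyed by a deformation, and the regularity is linear in $N$. The idea of putting a combinatorial configuration into a moduli problem is familiar from Vakil's work \cite{Vak}; the point here is that $N^2$ independent choices cost only $O(N)$ in the second Chern class.

The upper bound is proved in Section \ref{sec:serre}. Like the known estimates for Chow varieties and Hilbert schemes, see for instance \cite{Cat}, it rests on B\'ezout's theorem. The work consists in describing the curves given by the Serre construction with only $O(n^2)$ parameters. The main results are assembled in Section \ref{sec:count}.

\section{Monads associated to sheaves on a surface}\label{sec:monads}

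Set $S=\CC[x_0,x_1,x_2,x_3]$. We use the standard properties of Castelnuovo--Mumford regularity, see \cite[Section 1.8]{Laz}. If $\cF$ is $a$-regular and $l\ge a$, then $\cF(l)$ is globally generated and the module $\bigoplus_{j\ge l}H^0(\cF(j))$ has a linear resolution. In particular, $\cF$ is determined by the multiplication map $H^0(\cF(l))\otimes S_1\to H^0(\cF(l+1))$. The tensor product of an $a$-regular and a $b$-regular vector bundle is $(a+b)$-regular, and the $j$-th exterior power of an $a$-regular vector bundle is $ja$-regular. Finally, Serre duality gives, for a vector bundle $\cF$ with $b$-regular dual,
\begin{equation}\label{vanish}
H^i(\cF(l))=0\qquad\text{for } i\le2 \text{ and } l\le -b-3 .
\end{equation}

\begin{defi}\label{adm}
Let $k\ge1$. A coherent sheaf $\cN$ on $\PP^3$ is \emph{$k$-good} if
\begin{enumerate}[label=(\alph*)]
\item $\cN$ is Cohen--Macaulay of pure dimension 2, and $s:=c_1(\cN)\le k$;
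\item every stalk of $\cN$ is generated by two elements, and the closed set $W$ where two generators are needed has dimension at most 1;
\item $\cN$ is $0$-regular and $\cN^D:=\sExt^1(\cN,\op3)$ is $k$-regular.
\end{enumerate}
\end{defi}

In this section and the next we fix a $k$-good sheaf $\cN$, a $k$-regular stable rank 2 bundle $\cE_0$ with $c_1(\cE_0)=e$, and an integer $h\ge30k$. Note that $\cE_0^\vee\simeq\cE_0(-e)$ is also $k$-regular. We denote by $\langle\ ,\ \rangle$ the determinant form $\Lambda^2\cE_0^\vee\simeq\op3(-e)$.

For three sections of $\cN$, failing to generate $\cN$ at a given point is a condition of codimension 2 on $W$, and of codimension 3 on the rest of the support. Thus three general sections give an exact sequence
\begin{equation}\label{res}
0\longrightarrow\cP\stackrel{\varphi}{\longrightarrow}\op3^{\oplus3}\longrightarrow\cN\longrightarrow0 ,
\end{equation}
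where $\cP$ is a rank 3 bundle. The morphism $\varphi=(\varphi_1,\varphi_2,\varphi_3)$, with $\varphi_i\in H^0(\cP^\vee)$, has rank 1 on $W$ and rank 2 on the rest of the support of $\cN$. We identify $\Lambda^3\cP^\vee=\op3(s)$ and $\Lambda^2\cP^\vee=\cP(s)$, so that the pairing between $\cP^\vee$ and $\cP(s)$ is the wedge product. Dualizing display \eqref{res} shows that $\cP^\vee$ is $k$-regular, hence $\cP$ is $3k$-regular.

The middle term of our monad is the rank 8 bundle
$$ \cH:=\cP(h)\oplus\cE_0\oplus\cP^\vee(e-h). $$
A morphism $\cH\to\op3(h)$ is a triple in $H^0(\cP^\vee)\oplus H^0(\cE_0^\vee(h))\oplus H^0(\cP(2h-e))$. The formula
$$ \{(\psi,\gamma,\sigma),(\psi',\gamma',\sigma')\}:=\psi\wedge\sigma'-\psi'\wedge\sigma+\langle\gamma,\gamma'\rangle $$
defines a symplectic form on $\cH^\vee$ with values in $\op3(-e)$, by means of which we identify $\cH=\cH^\vee(e)$. If $\alpha=(\alpha_1,\alpha_2,\alpha_3):\cH\to\op3(h)^{\oplus3}$ is surjective and $\{\alpha_i,\alpha_j\}=0$ for all $i,j$, then, setting $\beta:=\alpha^\vee(e)$, we get a self-dual monad
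\begin{equation}\label{monad}
\op3(e-h)^{\oplus3}\stackrel{\beta}{\longrightarrow}\cH\stackrel{\alpha}{\longrightarrow}\op3(h)^{\oplus3}.
\end{equation}

We now write down such a morphism $\alpha$. Choose
$$ p\in H^0(\cE_0^\vee(h-18k))\qquad\text{and}\qquad v=(v_1,v_2,v_3)\in S_{18k}^{\oplus3} $$
so that, at every $x\in W$, we have $p(x)\ne0$ and $v(x)\notin\operatorname{im}\varphi(x)$. General choices will do, since each requirement fails in codimension 2 and $\dim W\le1$. Given
$$ \lambda_i\in H^0(\cE_0^\vee\otimes\cP^\vee(h-s))\qquad\text{and}\qquad g_i\in S_{2h-e-s}, $$
where the index $i$ is read modulo 3, define sections of $\cE_0^\vee(h)$ by
$$ \delta_i:=\lambda_i\wedge\varphi_{i+1}\wedge\varphi_{i+2},\qquad \gamma_i:=v_ip+\delta_i,\qquad \theta_i:=v_ip+\tfrac12\delta_i, $$
and sections of $\Lambda^2\cP^\vee(2h-e-s)=\cP(2h-e)$ by
$$ \sigma_i:=\varphi_{i+2}\wedge\langle\lambda_i,\theta_{i+1}\rangle-\varphi_{i+1}\wedge\langle\lambda_i,\theta_{i+2}\rangle+g_i\,\varphi_{i+1}\wedge\varphi_{i+2}. $$
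Here $\wedge$ acts on the factors $\cP^\vee$ and $\langle\ ,\ \rangle$ on the factors $\cE_0^\vee$. Set $\alpha_i:=(\varphi_i,\gamma_i,\sigma_i)$.

\begin{prop}\label{exist}
For general $\lambda_i$ and $g_i$, display \eqref{monad} is a monad. Its cohomology $\cE$ is a stable rank 2 bundle with $c_1(\cE)=e$ and
\begin{equation}\label{c2}
c_2(\cE)=c_2(\cE_0)+2\ch_2(\cN)+s(2h-e).
\end{equation}
\end{prop}

\begin{proof}
We have $\varphi_1\wedge\sigma_2=\langle\delta_2,\theta_1\rangle$ and $\varphi_2\wedge\sigma_1=\langle\delta_1,\theta_2\rangle$. Since $\langle p,p\rangle=0$, we also have $\langle\gamma_1,\gamma_2\rangle=\langle\theta_1,\delta_2\rangle+\langle\delta_1,\theta_2\rangle$. Hence $\{\alpha_1,\alpha_2\}=0$, and the other two equations follow by cyclic symmetry.

Next, we estimate the codimension of the set of parameters $(\lambda_i,g_i)$ for which $\alpha$ is not surjective at a given point $x$ of the support of $\cN$. This happens when $\sum\zeta_i\alpha_i(x)=0$ for some nonzero $\zeta\in\CC^3$. By global generation, the values of the $\lambda_i$ and $g_i$ at $x$ are arbitrary. Everything below is evaluated at $x$.

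Suppose that $x\notin W$. The equation $\sum\zeta_i\varphi_i=0$ determines $\zeta$ up to a scalar, and $\varphi_{i+1}\wedge\varphi_{i+2}=\zeta_i\kappa$ with $\kappa\neq0$. The vanishing of
$$ \sum\zeta_i\gamma_i=\Big(\sum\zeta_iv_i\Big)p+\Big(\sum\zeta_i^2\lambda_i\Big)\wedge\kappa $$
imposes two independent affine linear conditions on the $\lambda_i$. The $g_i$ enter $\sum\zeta_i\sigma_i$ through the term $(\sum\zeta_i^2g_i)\kappa$, so there is at least one more condition. The codimension is at least 3.

Suppose that $x\in W$. Then $\varphi_i=u_i\psi$ with $0\ne u\in\CC^3$ and $\psi\ne0$, so $\delta_i=0$ and $\gamma_i=\theta_i=v_ip$. By the choice of $p$ and $v$, the equations $\sum\zeta_i\varphi_i=0$ and $\sum\zeta_i\gamma_i=0$ allow us to assume that $\zeta$ is the cross product $v\times u\ne0$. Then $\sigma_i=\zeta_i\,\psi\wedge\langle\lambda_i,p\rangle$, and the vanishing of
$$ \sum\zeta_i\sigma_i=\psi\wedge\Big\langle\sum\zeta_i^2\lambda_i,\ p\Big\rangle $$
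is a condition of codimension 2.

Since $\dim\cN=2$ and $\dim W\le1$, a general $\alpha$ is surjective everywhere. The cohomology $\cE$ is then a rank 2 bundle, whose class in the Grothendieck group is $[\cE_0]-[\cN(h)]-[\cN(h)]^\vee\cdot[\op3(e)]$. This gives the Chern classes. Finally, $H^0(\cH)=H^0(\cP(h))$, by the stability of $\cE_0$ and display \eqref{vanish}. On this space $\alpha$ coincides with $\varphi$, which is injective. Thus $H^0(\cE)=0$, and $\cE$ is stable.
\end{proof}

The purpose of the term $v_ip$ in $\gamma_i$, a product of two factors of large degree, is to ensure the following property. Let $V:=S^{\oplus3}$, with standard basis $\epsilon_1,\epsilon_2,\epsilon_3$ and the usual dot and cross products.

\begin{Lemma}\label{span}
The space $V_{2h-e-4}$ is spanned by the vectors $\epsilon_i\times\alpha(b)$, where $i=1,2,3$ and $b\in H^0(\cH(h-e-4))$.
\end{Lemma}

\begin{proof}
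Let $U\subset V$ be the graded submodule spanned by the vectors $\epsilon_i\times\alpha(b)$ with $b\in H^0_*(\cH)$. We must prove that $U$ and $V$ agree in degree $2h-e-4$. The identity
$$ \big((a\times a')\cdot w\big)\,y=(y\cdot a)\,a'\times w+(y\cdot a')\,w\times a+(y\cdot w)\,a\times a' $$
shows that a submodule containing $a\times V$ and $a'\times V$ also contains $fV$ for every coordinate $f$ of $a\times a'$.

Let $\Phi:=\varphi(H^0(\cP(3k)))\subset V_{3k}$, and let $J$ be the ideal generated by the coordinates of all $a\times a'$ with $a,a'\in\Phi$. Then $JV\subset U$. The ideal $J$ is generated in degree $6k$, and its zero set is $W$ because $\cP(3k)$ is globally generated. Therefore:

\smallskip
$(*)$ an ideal generated by $J$ and by forms of degree $j\ge6k$ with no common zero on $W$ contains a regular sequence of degrees $6k,6k,j,j$, and hence all forms of degree at least $12k+2j$.
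\smallskip

The coordinates of the vectors $a\times v$, with $a\in\Phi$, have degree $21k$ and no common zero on $W$. Like $J$, they annihilate $V/(U+v\times V)$. By $(*)$, this quotient vanishes in all degrees $\ge54k$, and in particular in degree $2h-e-4$.

It remains to show that $(v\times V)_{2h-e-4}\subset U$. For $\lambda\in H^0_*(\cP^\vee)$ we have
\begin{align*}
\varphi(\varphi_3\wedge\lambda)\times\epsilon_1&=(\lambda\wedge\varphi_2\wedge\varphi_3)\,\epsilon_2\times\epsilon_1,\\
\varphi(\varphi_2\wedge\lambda)\times\epsilon_1&=-(\lambda\wedge\varphi_2\wedge\varphi_3)\,\epsilon_3\times\epsilon_1.
\end{align*}
Let $b\in H^0(\cE_0(k))$. Taking $\lambda=\lambda_1(b)$ and using cyclic symmetry, we find $\delta_i(b)\,\epsilon_i\times V\subset U$ for each $i$. Since $\alpha(b)=p(b)v+\sum\delta_i(b)\epsilon_i$, it follows that $p(b)\,v\times V\subset U$. The forms $p(b)$ have degree $h-17k$ and no common zero on $W$. By $(*)$, every form of degree $\ge2h-22k$ multiplies $v\times V$ into $U$. As $v$ has degree $18k$, the module $U$ contains $v\times V$ in all degrees $\ge2h-4k$.
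\end{proof}

\section{Deformations of the monads}\label{sec:def}

Let $R=\CC[[t]]$. By a \emph{deformation} of a sheaf $\cF$ on $\PP^3$ we mean a coherent sheaf $\cF_R$ on $\PP^3_R$, flat over $R$, with special fiber $\cF$. Its generic fiber is denoted by $\cF_\eta$.

\begin{Theorem}\label{transfer}
Let $\cE$ be the bundle of Proposition \ref{exist}. For every deformation $\cE_R$ of $\cE$ there are a deformation $\cN_R$ of $\cN$ and isomorphisms
$$ H^1(\cE_\eta(l-h))\simeq H^0(\cN_\eta(l)),\qquad l=3k,\ 3k+1, $$
compatible with multiplication by linear forms.
\end{Theorem}

\begin{proof}
The monad in display \eqref{monad} yields two exact sequences
\begin{gather}
0\to\cE\to\coker\beta\to\op3(h)^{\oplus3}\to0,\label{ext1}\\
0\to\op3(e-h)^{\oplus3}\to\ker\alpha\to\cE\to0.\label{ext2}
\end{gather}
The second is the twisted dual of the first, by means of the induced form $\omega:\Lambda^2\cE\simeq\op3(e)$. The sheaf $\cE_R$ is locally free with determinant $\cO(e)$, so $\omega$ extends to $\cE_R$. Let $\xi_1,\xi_2,\xi_3\in H^1(\cE(-h))$ be the classes that define the extension in display \eqref{ext1}.

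\smallskip
\emph{Step 1: the classes $\xi_i$ lift to $H^1(\cE_R(-h))$.} By the theorem on formal functions, it is enough to show that any lifts modulo $t^r$ can be lifted modulo $t^{r+1}$. Represent the given lifts by \v Cech 1-cochains $\tilde\xi_i$ of $\cE_R(-h)$, so that $d\tilde\xi_i=t^r\tilde o_i$. The obstructions are the classes $o_i\in H^2(\cE(-h))$ of the cocycles $\tilde o_i$ modulo $t$. Consider
$$ \chi_{ij}:=\omega(o_i\cup\xi_j)\in H^3(\op3(e-2h))=S_{2h-e-4}^*. $$
The Leibniz rule gives
$$ d\,\omega(\tilde\xi_i\cup\tilde\xi_j)=t^r\big(\omega(\tilde o_i\cup\tilde\xi_j)-\omega(\tilde\xi_i\cup\tilde o_j)\big). $$
Since $H^3(\PP^3_R,\cO(e-2h))$ has no $t$-torsion, the cocycle in parentheses is a coboundary. Reducing modulo $t$, and using that $\omega$ is skew symmetric, we obtain
\begin{equation}\label{skew}
\chi_{ij}=\omega(\xi_i\cup o_j)=-\chi_{ji}.
\end{equation}

Up to sign, $(\chi_{i1},\chi_{i2},\chi_{i3})$ is the image of $o_i$ under the connecting map
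$$ \partial:H^2(\cE(-h))\to H^3(\op3(e-2h))^{\oplus3} $$
of the sequence in display \eqref{ext2}. It is therefore sent to zero in $H^3(\cH(-h))$ by $\beta$. By Serre duality, this means that
$$ \sum_j\chi_{ij}(\alpha_j(b))=0\qquad\text{for all } b\in H^0(\cH(h-e-4)). $$
By display \eqref{skew}, there is a linear functional $\chi$ on $V_{2h-e-4}$ with $\chi(f\,\epsilon_i\times\epsilon_j)=\chi_{ij}(f)$ for all $i,j$. The last equation says that $\chi$ kills every $\epsilon_i\times\alpha(b)$. Lemma \ref{span} gives $\chi=0$, that is, $\partial o_i=0$.

On the other hand, $H^2(\cP)=H^1(\cN)=0$, and together with display \eqref{vanish} this gives $H^2(\cH(-h))=0$. So its subspace $H^2((\ker\alpha)(-h))$ vanishes, and $\partial$ is injective. Hence $o_i=0$.

\smallskip
\emph{Step 2: the monad deforms.} The lifted classes define an extension $0\to\cE_R\to\cQ_R\to\cO(h)^{\oplus3}\to0$ on $\PP^3_R$, whose twisted dual is a class in $\Ext^1(\cE_R,\cO(e-h)^{\oplus3})$ lifting that of display \eqref{ext2}. Line bundles have no $H^1$ and no $H^2$, so the restriction map
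$$ \Ext^1(\cQ_R,\cO(e-h)^{\oplus3})\to\Ext^1(\cE_R,\cO(e-h)^{\oplus3}) $$
is bijective, and the same holds on the special fiber. We obtain an extension $\cH_R$ of $\cQ_R$ by $\cO(e-h)^{\oplus3}$, and hence a monad
$$ \cO(e-h)^{\oplus3}\longrightarrow\cH_R\stackrel{\alpha_R}{\longrightarrow}\cO(h)^{\oplus3} $$
with cohomology $\cE_R$, whose special fiber is the monad in display \eqref{monad}.

\smallskip
\emph{Step 3: the sheaf deforms.} The bundles $\cP\otimes\cE_0^\vee$ and $\cP\otimes\cP$ are $6k$-regular, so display \eqref{vanish} gives
$$ \Ext^1(\cP(h),\cH/\cP(h))=H^1(\cP^\vee\otimes\cE_0(-h))\oplus H^1(\cP^\vee\otimes\cP^\vee(e-2h))=0. $$
Thus the relative Quot scheme of $\cH_R$ is smooth over $R$ at the point $\cH/\cP(h)$, see \cite[Section 2.2]{HL}, and $\cP(h)$ extends to a subbundle $\cP_R(h)\subset\cH_R$. Restricting $\alpha_R$ to it we get a morphism $\varphi_R:\cP_R\to\cO^{\oplus3}$ with special fiber $\varphi$. As $\varphi$ is injective, so is $\varphi_R$, and $\cN_R:=\coker\varphi_R$ is a deformation of $\cN$.

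Let $l=3k$ or $3k+1$. Then $H^1(\cP(l))=0$, and $(\cH/\cP(h))(l-h)$ has no $H^0$ and no $H^1$ by display \eqref{vanish}. By semicontinuity, these vanishings also hold on the generic fiber. Therefore $H^0(\cH_\eta(l-h))=H^0(\cP_\eta(l))$ and $H^1(\cH_\eta(l-h))=0$, so that
$$ H^1(\cE_\eta(l-h))\simeq\coker\big(H^0(\cP_\eta(l))\to H^0(\cO_\eta(l))^{\oplus3}\big)\simeq H^0(\cN_\eta(l)). $$
These isomorphisms commute with multiplication by linear forms.
\end{proof}

\section{Sheaves on a quadruple quadric}\label{sec:quadric}

\subsection{Construction}

Let $Q=\{q=0\}$ be a smooth quadric, let $N\ge1$, and set $m:=N+9$. Choose distinct lines $A_1,\dots,A_m$ in one ruling and distinct lines $B_1,\dots,B_m$ in the other. We call their union the \emph{grid}, and set $p_{ij}:=A_i\cap B_j$. Fix an arbitrary subset
$$ \Gamma\subset\{1,\dots,N\}\times\{1,\dots,N\}, $$
that is, a bipartite graph on $N+N$ vertices.

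\begin{Lemma}\label{surface}
There is a surface $\Sigma$ of degree $m$ that cuts the grid on $Q$ and has the following property. At each point of the grid there are formal coordinates $x,y,z$ in which $Q=\{z=0\}$ and $\Sigma$ has equation
\begin{enumerate}[label=\textup{(\roman*)}]
\item $z-x$, if the point is not one of the $p_{ij}$;
\item $z-xy$, at the points $p_{ij}$ with $(i,j)\notin\Gamma$;
\item $z^2-xy$, at the points $p_{ij}$ with $(i,j)\in\Gamma$.
\end{enumerate}
In the last two cases, $A_i=\{x=z=0\}$ and $B_j=\{y=z=0\}$.
\end{Lemma}

\begin{proof}
Let $G_0$ be the product of the equations of the $m$ planes spanned by $A_i$ and $B_i$. For every $g\in S_{m-2}$, the surface $\Sigma=\{G_0+qg=0\}$ cuts the grid on $Q$, and so it is transversal to $Q$ away from the $p_{ij}$. It is singular at $p_{ij}$ for exactly one value of $g(p_{ij})$. Forms of degree $m-2\ge N$ take arbitrary values at the nodes of any subgrid with $N+1$ lines in each ruling. Hence the forms $g$ for which $\Sigma$ is singular at all points indexed by $\Gamma$ make up a nonempty affine space, and for its general member $\Sigma$ is smooth at the other $p_{ij}$. The singularities are ordinary double points: the quadratic part of the equation is nondegenerate on the tangent plane of $Q$, and we may add any multiple of $q^2$ to the equation. The normal forms follow from the Morse lemma, with $z$ as a parameter.
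\end{proof}

Consider the following divisors on $\Sigma$:
$$ X:=\sum_{i\le N}3A_i+\sum_{i>N}4A_i+\sum_{j\le N}B_j,\qquad X':=\sum_{i\le N}A_i+\sum_{j\le N}3B_j+\sum_{j>N}4B_j. $$
Each has degree $4m$, and $X+X'$ is the complete intersection $Z:=\Sigma\cap\{q^4=0\}$. Both are Cartier divisors, since at a point of type (iii) their equations are $xz$ and $yz$. Define
$$ \cN_\Gamma:=\big(\cI_X/(q^4)\big)(9m+10), $$
where $\cI_X\subset\op3$ is the ideal sheaf of $X$.

Away from the grid, $\cN_\Gamma$ is a line bundle on the octic surface $4Q$. At a point of the grid, let $G$ be the equation of $\Sigma$ given in Lemma \ref{surface}, and let $f,f'$ be the monomials that define $X,X'$ on $\Sigma$. Then $\cI_X=(f,G)$ and $z^4=ff'+uG$ for some $u$, so that $\cN_\Gamma$ is presented by the matrix $\left(\begin{smallmatrix}G&-f'\\ f&u\end{smallmatrix}\right)$, of determinant $z^4$. In cases (i) and (ii) this matrix is
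\begin{equation}\label{mat1}
\begin{pmatrix} z-w&-f'\\ f&(z^4-w^4)/(z-w)\end{pmatrix},\qquad ff'=w^4.
\end{equation}
Here $w=x$ and $f=x^a$ in case (i), where $a$ is the multiplicity of the line in $X$. In case (ii), $w=xy$ and $f$ is one of $x^3y$, $x^3$, $x^4y$, $x^4$. In case (iii) the matrix is
\begin{equation}\label{mat2}
\begin{pmatrix} z^2-xy&-yz\\ xz&z^2\end{pmatrix}.
\end{equation}
It follows that the set $W$ where $\cN_\Gamma$ needs two generators is the union of the curve $D:=\bigcup_{i\le N}(A_i\cup B_i)$ and the $81$ points $p_{ij}$ with $i,j>N$.

\begin{Lemma}\label{good}
The sheaf $\cN_\Gamma$ is $(17m+12)$-good, with $c_1(\cN_\Gamma)=8$ and $\ch_2(\cN_\Gamma)=68m+48$.
\end{Lemma}

\begin{proof}
Items (a) and (b) of Definition \ref{adm} follow from the local presentations, and $\ch_2(\cN_\Gamma)=-32-4m+8(9m+10)$.

For item (c), set $\cG:=\cI_X/\cI_Z$ and consider the exact sequence
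\begin{equation}\label{seqG}
0\to\cO_{4Q}(-m)\to\cI_X/(q^4)\to\cG\to0 .
\end{equation}
Let $L$ be a line of the grid, of multiplicity $a$ in $X$. Let $\pi_L$ be a product of $2m-1$ linear forms that vanishes on all the other lines, but not on $L$. Then $q^a\pi_L^4$ lies in the ideal of $X$, has degree at most $8m+4$, and generates $\cG$ at the generic point of $L$. So there is a morphism from a sum of copies of $\cO_Z(-8m-4)$ to $\cG$ whose cokernel has finite support. As $H^1(\cO_Z(l))=0$ for $l\ge m+5$, the sheaf $\cG$ is $(9m+10)$-regular. Since $\cO_{4Q}(-m)$ is $(m+7)$-regular, $\cI_X/(q^4)$ is $(9m+10)$-regular. The same argument applies to $X'$.

Now $\cG$ is a line bundle on the local complete intersection curve $X'$, hence so is $\sExt^2(\cG,\op3)$. Dualizing display \eqref{seqG}, we see that $(\cI_X/(q^4))^D$ is the kernel of a surjection from $\cO_{4Q}(m+8)$ onto this line bundle. Therefore $\cN_\Gamma^D\simeq(\cI_{X'}/(q^4))(-8m-2)$, which is $(17m+12)$-regular.
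\end{proof}

\subsection{Deformations}

The Fitting ideals $\Fitt_0$ and $\Fitt_1$ of a sheaf with a $2\times2$ presentation matrix are generated, respectively, by the determinant and by the entries of the matrix. All the entries in display \eqref{mat2} vanish to second order at the origin, which is not the case in display \eqref{mat1}. So $\Gamma$ can be read off from $\cN_\Gamma$, in the following sense.

\begin{defi}
A coherent sheaf $\cF$ on $\PP^3$ over an algebraically closed field \emph{has pattern $\Gamma$} if its support is a smooth quadric, the 1-dimensional part of the zero set of $\Fitt_1(\cF)$ consists of $N$ lines from each ruling, and these can be labeled $A_1',\dots,A_N'$ and $B_1',\dots,B_N'$ in such a way that
$$ \{\,p\ :\ \Fitt_1(\cF)_p\subset\mathfrak m_p^2\,\}=\{\,A_i'\cap B_j'\ :\ (i,j)\in\Gamma\,\}. $$
\end{defi}

Call two subsets of $\{1,\dots,N\}^2$ \emph{equivalent} if they differ by permutations of the rows and of the columns, and possibly a transposition. Any two patterns of one sheaf are equivalent.

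Let $\cN_R$ be a deformation of $\cN_\Gamma$. By flatness, the local presentation matrices lift to presentation matrices of $\cN_R$. In particular, $\Fitt_0(\cN_R)$ defines a divisor, with equation $F_R\in S_8\otimes R$ congruent to $q^4$ modulo $t$.

Write the completed local ring of $\PP^3_R$ at a point of the grid as $\Lambda[[z]]$, where $\Lambda=\CC[[x,y,t]]$ and $z$ is any lift of the coordinate $z$. Let $F$ be any local generator of $\Fitt_0(\cN_R)$ that lifts $z^4$. At a point of type (i) or (ii), Weierstrass preparation followed by row and column operations brings the presentation matrix of $\cN_R$ to the form $\left(\begin{smallmatrix}z-w&-f'\\ f&u\end{smallmatrix}\right)$, with determinant $F$, where now $w,f,f'\in\Lambda$ are lifts of the series in display \eqref{mat1}. Consequently,
\begin{equation}\label{factor}
ff'=F|_{z=w}\qquad\text{in }\Lambda.
\end{equation}
In case (ii), the Morse lemma with parameters allows us to change $x,y$ by multiples of $t$ so that $w=xy+c$ with $c\in tR$.

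The first step is to show that the support remains a quadruple quadric. This is what the 81 isolated points of $W$ are for.

\begin{Lemma}\label{fourth}
There is $q_R\in S_2\otimes R$, congruent to $q$ modulo $t$, such that $F_R=q_R^4$.
\end{Lemma}

\begin{proof}
Suppose that $F_R\equiv q_r^4+t^rH$ modulo $t^{r+1}$, where $r\ge1$, $H\in S_8$, and $q_r$ lifts $q$. We will prove that $q^3$ divides $H$. Then $q_{r+1}:=q_r+t^rH/(4q^3)$ satisfies $F_R\equiv q_{r+1}^4$ modulo $t^{r+1}$, and the lemma follows by induction.

We work at a point $p_{ij}$ with $i,j>N$, where $f\equiv x^4$ and $f'\equiv y^4$ modulo $t$. Trivialize $\op3(2)$ formally so that $q$ becomes the coordinate $z$, take $q_r$ as the lift of this coordinate, and take $F=F_R$. Setting $H_0:=H(x,y,xy)\in\CC[[x,y]]$, display \eqref{factor} reads
$$ ff'\equiv(xy+c)^4+t^rH_0\pmod{t^{r+1}}. $$
Let $\rho$ be the largest integer in $[1,r]$ such that, after multiplying $f$ by a unit and $f'$ by its inverse, we have $f\equiv x^4$, $f'\equiv y^4$ and $c\equiv0$ modulo $t^\rho$. Denote the coefficients of $t^\rho$ by a subscript. If $\rho<r$, then
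$$ y^4f_\rho+x^4f'_\rho=4c_\rho x^3y^3. $$
This forces $c_\rho=0$ and $(f_\rho,f'_\rho)=(\kappa x^4,-\kappa y^4)$ for some $\kappa$. Multiplying $f$ by $1-\kappa t^\rho$, we contradict the maximality of $\rho$. So $\rho=r$, and the coefficient of $t^r$ shows that
\begin{equation}\label{H0}
H_0\in(x^4,\ y^4,\ x^3y^3).
\end{equation}

Assume that $H=q^lH'$, where $l\le2$ and $q$ does not divide $H'$. The coefficient of $x^ly^l$ in $H_0$ is $H'(p_{ij})$, and it vanishes by display \eqref{H0}. Thus $H'|_Q$ is a nonzero form of bidegree at most $(8,8)$ that vanishes on a product of two sets of 9 points in $\PP^1\times\PP^1$. This is impossible.
\end{proof}

Let $Q_R:=\{q_R=0\}$, which is smooth over $R$. From now on, $z$ is a local equation of $Q_R$, and $F=z^4$.

\begin{Lemma}\label{rigid}
At every point of the grid, the coordinates $x,y$ can be changed by multiples of $t$ so that $\cN_R$ is presented over $\Lambda[[z]]$ by the same matrix, \eqref{mat1} or \eqref{mat2}, as $\cN_\Gamma$.
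\end{Lemma}

\begin{proof}
In cases (i) and (ii) we have $ff'=w^4$ in the factorial ring $\Lambda$. In case (i) we take $w$ as the coordinate $x$. In case (ii), if $c\ne0$, then $w=xy+c$ has at most an isolated singularity, so it is irreducible. Then $f$ is a unit times a power of $w$, which is absurd because $f$ does not reduce to a unit times a power of $xy$ modulo $t$. So $w=xy$. In both cases, unique factorization shows that $f$ and $f'$ are the original monomials up to mutually inverse units. These units are removed by rescaling a row and a column.

In case (iii), the completed stalk of $\cN_R$ is Cohen--Macaulay of dimension 3, and its reduction modulo $(x,y,t)$ is $(\CC[z]/(z^2))^{\oplus2}$. Hence it is a free $\Lambda$-module, with a basis formed by the two generators and their products with $z$. It is therefore presented by a matrix $z^2I+zM_1+M_0$, where $M_0$ and $M_1$ have entries in $\Lambda$ and
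$$ M_1\equiv\begin{pmatrix}0&-y\\ x&0\end{pmatrix},\qquad M_0\equiv\begin{pmatrix}-xy&0\\0&0\end{pmatrix}\pmod t. $$
The determinant is a Weierstrass polynomial that generates the ideal $(z^4)$, so it equals $z^4$. With $\Delta:=\det M_1$, this means
\begin{equation}\label{nilp}
\tr M_1=0,\qquad \tr M_0=-\Delta,\qquad \tr(M_1M_0)=0,\qquad \det M_0=0.
\end{equation}

We claim that $\Delta$ divides $M_0$. Since $\Delta\equiv xy$ modulo $t$, it is square free, and we may localize $\Lambda$ at one of its prime factors. Then $\Delta$ is a uniformizer. Over the residue field, $M_1$ is traceless, and it is nonzero because its off-diagonal entries have no common factor. So $M_1$ has a cyclic vector, and in a suitable basis
$$ M_1=\begin{pmatrix}0&-\Delta\\1&0\end{pmatrix},\qquad M_0=\begin{pmatrix}a_{11}&a_{12}\\ a_{21}&a_{22}\end{pmatrix}. $$
Display \eqref{nilp} becomes $a_{11}+a_{22}=-\Delta$, $a_{12}=\Delta a_{21}$ and $a_{11}a_{22}=\Delta a_{21}^2$. The first and third equations show that $\Delta$ divides $a_{11}$ and $a_{22}$. It then divides $a_{21}$ and $a_{12}$ as well, which proves the claim.

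Write $M_0=-\Delta\Pi$. Then $\tr\Pi=1$ and $\det\Pi=0$, so $\Pi$ is an idempotent, congruent to $\operatorname{diag}(1,0)$ modulo $t$. After conjugating by a matrix congruent to the identity, $\Pi=\operatorname{diag}(1,0)$. The equations $\tr M_1=\tr(M_1\Pi)=0$ now say that the diagonal of $M_1$ is zero. Taking its other entries as the new coordinates $x$ and $-y$, we recover the matrix in display \eqref{mat2}.
\end{proof}

\begin{prop}\label{pattern}
The geometric generic fiber of every deformation of $\cN_\Gamma$ has pattern $\Gamma$.
\end{prop}

\begin{proof}
By Lemma \ref{fourth}, its support is a smooth quadric. Let $D_R$ be the divisorial part of the zero set of $\Fitt_1(\cN_R)$ in the regular scheme $Q_R$. By Lemma \ref{rigid}, $D_R$ has special fiber $D$. It is smooth over $R$ at the smooth points of $D$, and has formal equation $xy=0$ at the nodes. So the normalization of $D_R$ is smooth and proper over $R$, and its special fiber is the disjoint union of the $2N$ lines of $D$. Since $R$ is complete, the normalization has $2N$ connected components. Hence the generic fiber of $D_R$ consists of lines $A_i'$ and $B_j'$ that specialize to $A_i$ and $B_j$, for $i,j\le N$. The $A_i'$ are pairwise disjoint, so are the $B_j'$, and $A_i'$ meets $B_j'$ at the generic point of the section $x=y=z=0$ through $p_{ij}$.

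The points $p$ of the fibers at which $\Fitt_1$ is contained in $\mathfrak m_p^2$ form the closed subset of $\PP^3_R$ defined by $\Fitt_1(\cN_R)$ and its first derivatives relative to $R$. This subset is proper over $R$. By Lemma \ref{rigid}, it is the union of the sections $x=y=z=0$ through the points $p_{ij}$ with $(i,j)\in\Gamma$.
\end{proof}

\section{Serre construction and the upper bound}\label{sec:serre}

In this section $n\ge2$, and all the constants implied by the symbol $O$ are absolute.

Let $\cE\in\cB(e,n)$. By a theorem of Hartshorne \cite[Theorem 0.1]{H82}, $H^0(\cE(\tau))\ne0$ if $e=0$ and $\tau>\sqrt{3n+1}-2$, or if $e=-1$ and $\tau>\sqrt{3n+1/4}-3/2$. So the least $\tau$ with $H^0(\cE(\tau))\neq0$ satisfies $1\le\tau\le2\sqrt n$. A nonzero section gives an exact sequence
\begin{equation}\label{serre}
0\to\op3\to\cE(\tau)\to\cI_Y(r)\to0,\qquad r:=2\tau+e\ge1,
\end{equation}
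where $Y$ is a local complete intersection curve with $\omega_Y\simeq\cO_Y(r-4)$, see \cite[Theorem 1.1]{H78}. Its degree $d=n+\tau(\tau+e)$ satisfies $n\le d\le5n$, and its Hilbert polynomial is $\mathsf p(l)=dl+d(4-r)/2$. The curve $Y$ need not be reduced.

After a projective transformation, we assume that $Y$ does not meet the line $x_0=x_1=0$. The projection $\pi=(x_0:x_1):Y\to\PP^1$ is then finite and flat of degree $d$. The spectrum of $\cE$ consists of $n$ integers, and it is connected and symmetric \cite[Section 7]{H80}, so $H^1(\cE(l))=0$ for $l\le-n-1$. Display \eqref{serre} then gives $H^0(\cO_Y(-n-1))=0$. Hence all the line bundle summands of $\pi_*\cO_Y$ have degree at most $n$, and
\begin{equation}\label{h0Y}
h^0(\cO_Y(l))\le d(l+n+1)\qquad\text{for } l\ge0.
\end{equation}

Set $t=x_1/x_0$, $y=x_2/x_0$, $z=x_3/x_0$ and $K=\CC(t)$. We regard forms as elements of $K[y,z]$ by setting $x_0=1$. The generic fiber of $\pi$ is a subscheme of length $d$ of $\operatorname{Spec}K[y,z]$. We will use several times that, in a quotient of $K[y,z]$ of dimension at least $j$, the monomials of degree less than $j$ span a subspace of dimension at least $j$.

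\subsection{Equations with few monomials}

Let $I_Y\subset S$ be the homogeneous ideal of $Y$.

\begin{Lemma}\label{sparse}
There are three forms $P_1,P_2,P_3\in(I_Y)_{5d}$, involving at most $38d^2$ monomials altogether, such that $\dim_KK[y,z]/(P_1,P_2,P_3)<4d$.
\end{Lemma}

\begin{proof}
Let $\mathfrak a\subset K[y,z]$ be the ideal generated by $(I_Y)_{5d}$. By display \eqref{h0Y}, we have $\dim(S/I_Y)_{5d}\le d(6d+1)$. If $\mathfrak a$ had colength at least $2d$, there would be $2d$ monomials in $y,z$, of degree less than $2d$, linearly independent modulo $\mathfrak a$ over $K$. Their products with $1,t,\dots,t^{3d+1}$ would give $2d(3d+2)$ linearly independent elements of $(S/I_Y)_{5d}$, which is too many. So $\mathfrak a$ has colength less than $2d$.

Choose a set $\mathfrak B$ of at most $7d^2$ monomials that gives a basis of $(S/I_Y)_{5d}$. Then $(I_Y)_{5d}$ has a basis each of whose elements involves only one monomial outside $\mathfrak B$. We claim that $1+5d+25d^2\le31d^2$ of these elements suffice to generate $\mathfrak a$. Take any one of them and, for each of its at most $5d$ irreducible factors in $K[y,z]$, another one that is not divisible by this factor. By B\'ezout's theorem, the ideal generated so far has colength at most $25d^2$. So we reach $\mathfrak a$ after adding at most $25d^2$ further elements.

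Let $P_1,P_2,P_3$ be general $\CC$-linear combinations of these generators. Since $\CC$ is Zariski dense in $\overline K$, they satisfy any given nonempty open condition on $\overline K$-linear combinations. Thus $P_1$ and $P_2$ have finitely many common zeros in $\overline K^2$, and they generate a reduction of $\mathfrak a$ at each zero of $\mathfrak a$, while $P_3$ does not vanish at their other common zeros. At a zero of $\mathfrak a$, the colength of $(P_1,P_2)$ is then the Hilbert--Samuel multiplicity of $\mathfrak a$. By Lech's inequality \cite{Lech}, in a regular local ring of dimension 2 this multiplicity is at most twice the colength of $\mathfrak a$.
\end{proof}

To single out $Y$ inside the scheme defined by $P_1,P_2,P_3$ we use its inverse system, in the sense of Macaulay. By duality for $\pi$, an isomorphism $\cO_Y\simeq\omega_Y(4-r)$ corresponds to a morphism $\pi_*\cO_Y\to\op1(2-r)$ whose composition with the multiplication is a perfect pairing on $\pi_*\cO_Y$. At the generic point of $\PP^1$ we get a $K$-linear map $\mu:K[y,z]\to K$ with the following properties:
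\begin{enumerate}[label=\textbf{M.\arabic*}]
\item\label{M1} the \emph{moment} $\mu_{ab}:=\mu(y^az^b)$ is a polynomial in $t$ of degree at most $a+b+1$;
\item\label{M2} $\mu$ vanishes on the ideal generated by $I_Y$, and a form $f$ lies in $I_Y$ as soon as $\mu(fy^az^b)=0$ for all $a+b<d$.
\end{enumerate}
Indeed, $\mu_{ab}$ comes from a section of $\op1(a+b+2-r)$. For \ref{M2}, note that $f$ vanishes on $Y$ if it vanishes on the generic fiber of $\pi$, by flatness.

\subsection{Counting families}

\begin{Lemma}\label{linalg}
Consider matrices with at most $\Delta$ rows and columns, whose entries are polynomials of degree at most $\Delta$ in $u\in\CC^\ell$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For each such matrix $M$ there are at most $(\ell+1)(\Delta+1)$ square matrices, with entries of degree at most $\Delta^2$, such that for every $u$ the columns of one of them, evaluated at $u$, span $\ker M(u)$.
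\item The subset of $\CC^\ell$ on which finitely many such matrices have prescribed ranks has at most $\Delta^{2\ell}$ irreducible components.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix a rank $\rho\geq1$, and let $A,B$ be constant matrices such that $AMB$ has size $\rho\times\rho$. Wherever $M$ has rank $\rho$ and $\det(AMB)\ne0$, the columns of
$$ \det(AMB)\cdot I-B\adj(AMB)AM $$
span $\ker M=\ker AM$. Given a subvariety of the locus of rank $\rho$, the determinant does not vanish identically on any of its components when $A,B$ are general. So $\ell+1$ choices of $(A,B)$ cover this locus. For $\rho=0$ we use the identity matrix. This proves (a).

The set in (b) is open in a closed set defined by minors, which have degree at most $\Delta^2$. By B\'ezout's inequality, see \cite[Section 12.3]{Ful}, a subset of $\CC^\ell$ defined by any number of polynomials of degree at most $j$ has at most $j^\ell$ irreducible components.
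\end{proof}

\begin{Theorem}\label{upper}
We have $\nu(e,n)\le n^{O(n^2)}$.
\end{Theorem}

\begin{proof}
The connected group $\operatorname{PGL}_4$ preserves each irreducible component of $\cB(e,n)$. It is therefore enough to find $n^{O(n^2)}$ irreducible varieties, mapping to $\cB(e,n)$, whose images contain all the bundles $\cE$ as in display \eqref{serre} with $Y$ disjoint from the line $x_0=x_1=0$. We may fix $\tau$, and hence $r$, $d$ and $\mathsf p$. Set $l_0:=50n^2$. This is at least the Gotzmann number $\binom d2+\mathsf p(0)$ of $\mathsf p$.

\smallskip
\emph{Step 1: the moments.} Take $P_1,P_2,P_3$ as in Lemma \ref{sparse}, and a set $\mathfrak S$ of fewer than $4d$ monomials $y^az^b$, of degree less than $4d$, that spans $K[y,z]/(P_1,P_2,P_3)$. There are $n^{O(n^2)}$ possibilities for $\mathfrak S$ and for the set of monomials involved in the $P_i$, so we may fix both. Let $u\in\CC^\ell$ be the vector formed by the coefficients of the $P_i$ and by the coefficients of the moments $\mu_{ab}$ with $y^az^b\in\mathfrak S$. By \ref{M1}, we have $\ell=O(n^2)$.

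Set $L:=l_0+d+(15d)^4$. Consider the following homogeneous linear system over $\CC$. The unknowns are a scalar $\kappa$ and polynomials $\mu'_{ab}\in\CC[t]$ of degree at most $a+b+1$, for $a+b\le L+5d$; the latter are regarded as the moments of a $K$-linear functional $\mu'$. The equations are
$$ \mu'(y^az^bP_i)=0\quad(a+b\le L,\ i=1,2,3),\qquad\qquad \mu'_{ab}=\kappa\mu_{ab}\quad(y^az^b\in\mathfrak S). $$
The matrix of this system has size $n^{O(1)}$, and its entries have degree at most 1 in $u$.

Suppose that $u$ comes from $Y$. Then $(\kappa,\mu')=(1,\mu)$ is a solution. By Hermann's bound, see \cite{Her} and \cite[Appendix]{MM}, a polynomial of degree $j$ in the ideal generated by three polynomials $P_i$ of degree at most $5d$ in two variables can be written as $\sum g_iP_i$ with $\deg g_i\le j+(15d)^4$. So every monomial in $y,z$ of degree at most $l_0+d$ is a $K$-linear combination of $\mathfrak S$ and of the $y^az^bP_i$ with $a+b\le L$. Hence every solution satisfies $\mu'_{ab}=\kappa\mu_{ab}$ for $a+b\le l_0+d$.

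By Lemma \ref{linalg}(a), there are $n^{O(1)}$ polynomial maps on $\CC^\ell$, of degree $n^{O(1)}$ and independent of $Y$, one of which sends $u$ to a nonzero multiple of $(\mu_{ab})_{a+b\le l_0+d}$.

\smallskip
\emph{Step 2: the ideal.} By \ref{M2}, the space $(I_Y)_{l_0}$ is the kernel of a matrix of size $n^{O(1)}$ whose entries are linear in the coefficients of these moments. We apply Lemma \ref{linalg}(a) again, and obtain $n^{O(1)}$ families $(I_u)_{u\in\CC^\ell}$ of homogeneous ideals. Each is generated by $\dim S_{l_0}$ forms of degree $l_0$, whose coefficients are polynomials of degree $n^{O(1)}$ in $u$. For every $Y$ under consideration, $(I_Y)_{l_0}=(I_u)_{l_0}$ for some member of one of these families.

\smallskip
\emph{Step 3: the bundle.} Fix one of the families and set $j:=l_0-r+4$. For an integer $c$, let $T_c\subset\CC^\ell$ be the reduced locally closed subset defined by
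$$ \dim(S/I_u)_{l}=\mathsf p(l)\quad(l=l_0,\ l_0+1),\qquad \dim\big(S/(I_u,x_0^j,x_1^j)\big)_{l_0+j}=c. $$
There are $n^{O(1)}$ values of $c$ to consider, and each $T_c$ has at most $n^{O(n^2)}$ irreducible components by Lemma \ref{linalg}(b). By Gotzmann's persistence and regularity theorems \cite{Got}, the ideals $I_u$ define over $T_c$ a flat family of $l_0$-regular subschemes $Y_u$ with Hilbert polynomial $\mathsf p$, and $(S/I_u)_l=H^0(\cO_{Y_u}(l))$ for $l\ge l_0$. Moreover, each of our curves $Y$ is $l_0$-regular, so it occurs in one of these flat families.

On the open subset $T_c^\circ$ where $Y_u$ misses the line $x_0=x_1=0$, the Koszul complex of $x_0^j,x_1^j$ is an exact sequence
$$ 0\to\cO_{Y_u}(r-4)\to\cO_{Y_u}(l_0)^{\oplus2}\to\cO_{Y_u}(l_0+j)\to0. $$
Hence the spaces $\Ext^1(\cI_{Y_u}(r),\op3)\simeq H^1(\cO_{Y_u}(r-4))^*$ have constant dimension $c$. They form a vector bundle over $T_c^\circ$, whose total space carries a universal extension \cite{Lan} and has as many irreducible components as $T_c^\circ$. The extensions that are locally free and stable form an open subset, which maps to $\cB(e,n)$ after twisting by $\op3(-\tau)$. The irreducible components of these open subsets are the required varieties.
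\end{proof}

\section{The number of components of the moduli space}\label{sec:count}

The minimal Horrocks monad of a rank 2 bundle $\cE$ with $c_1(\cE)=e$ has the form $\widetilde F_0^\vee(e)\to\widetilde F_1\to\widetilde F_0$, where $F_1\to F_0$ is the minimal free presentation of $H^1_*(\cE)$; see \cite{R84}, \cite[Proposition 3.2]{HR91} and \cite[Section 2]{FJ}. By the \emph{type} of $\cE$ we mean the function $l\mapsto h^1(\cE(l))$, together with the graded free modules $F_0$ and $F_1$. The type determines the spectrum and the terms of the minimal monad, and it is constant on a dense open subset of each irreducible component of $\cB(e,n)$.

\begin{Theorem}\label{lower}
Let $e\in\{0,-1\}$. For every sufficiently large admissible $n$, the moduli space $\cB(e,n)$ has at least $2^{n^2/10^8}$ irreducible components whose general points all have the same spectrum and minimal Horrocks monads with the same terms.
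\end{Theorem}

\begin{proof}
Fix once and for all one bundle in $\cB(e,n_0)$ for each admissible $n_0\le16$. Given $n$, set
$$ m:=\lfloor n/9000\rfloor,\qquad N:=m-9,\qquad k:=17m+12. $$
We take $n$ so large that $N\ge1$ and all the fixed bundles are $k$-regular. Define integers $h$ and $n_0$ by
$$ n=n_0+136m+96-8e+16h,\qquad 1\le n_0\le16. $$
Then $n_0$ has the same parity as $n$, so it is admissible; let $\cE_0$ be the corresponding bundle. Moreover, $h\ge554m-8\ge30k$. By Lemma \ref{good} and Proposition \ref{exist}, every $\Gamma\subset\{1,\dots,N\}^2$ gives a stable bundle $\cE_\Gamma$, constructed from $\cN_\Gamma$, $\cE_0$ and $h$. Display \eqref{c2} shows that $\cE_\Gamma\in\cB(e,n)$.

We claim that if $\cE_\Gamma$ and $\cE_{\Gamma'}$ lie in a common irreducible component, then $\Gamma$ and $\Gamma'$ are equivalent. Recall that $\cB(e,n)$ is the geometric quotient of an open subset of a Quot scheme by a connected group, see \cite[Section 4.3]{HL}. The preimage of the component is irreducible, so any two of its points lie on an irreducible curve. We thus find a smooth connected curve $T$ and a vector bundle $\cF$ on $\PP^3\times T$ having $\cE_\Gamma$ and $\cE_{\Gamma'}$ as fibers at two closed points. Completing $T$ at these points and applying Theorem \ref{transfer}, we obtain deformations $\cN_R$ of $\cN_\Gamma$ and $\cN'_R$ of $\cN_{\Gamma'}$.

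Embed the fraction fields of the two completed local rings, over $\CC(T)$, into one algebraically closed field $\Omega$. The geometric generic fibers $\cN_\Omega$ and $\cN'_\Omega$ are $0$-regular, by semicontinuity. So each is determined by the multiplication map between its spaces of sections in degrees $3k$ and $3k+1$. By Theorem \ref{transfer}, both of these maps are isomorphic to
$$ H^1(\cF_\Omega(3k-h))\otimes S_1\longrightarrow H^1(\cF_\Omega(3k+1-h)). $$
Hence $\cN_\Omega\simeq\cN_\Omega'$. By Proposition \ref{pattern}, this sheaf has both pattern $\Gamma$ and pattern $\Gamma'$, which proves the claim.

An equivalence class has at most $2(N!)^2$ elements. Therefore, at least $2^{N^2-1}/(N!)^2$ irreducible components of $\cB(e,n)$ contain one of the bundles $\cE_\Gamma$.

It remains to count the types of their general points. In display \eqref{monad}, the bundle $\coker\beta$ is $2h$-regular, of rank 5 and first Chern class $3h+e$. So $\ker\alpha\simeq(\Lambda^4\coker\beta)(-3h)$ is $11h$-regular, and then so is $\cE_\Gamma$. Since $11h\le n$, the general point $\cE$ of any component through $\cE_\Gamma$ is $n$-regular. Together with the vanishing of $H^1(\cE(l))$ for $l\le-n-1$, recalled in Section \ref{sec:serre}, this shows that $H^1_*(\cE)$ lives in degrees between $-n$ and $n$.

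The ranks in the linear resolution of $\bigoplus_{l\ge n}H^0(\cE(l))$ are determined by the Hilbert polynomial, and they are bounded by a polynomial in $n$. Computing cohomology with this resolution, we see that the length of $H^1_*(\cE)$ is at most $n^{O(1)}$. By the Koszul complex, $F_0$ and $F_1$ have rank at most four times this length, and their generators have degrees between $-n$ and $n+1$. So there are at most $n^{O(n)}$ possible types, and one of them is shared by at least
$$ 2^{N^2-O(n\log n)}=2^{(n/9000)^2-O(n\log n)} $$
components. This exceeds $2^{n^2/10^8}$ when $n$ is large.
\end{proof}

Theorems \ref{upper} and \ref{lower} together give the order of growth.

\begin{Theorem}\label{main}
There is a constant $C$ such that, for $e\in\{0,-1\}$ and every sufficiently large admissible $n$, the number $\nu(e,n)$ of irreducible components of $\cB(e,n)$ satisfies
$$ 10^{-8}\,n^2\ \le\ \log_2\nu(e,n)\ \le\ Cn^2\log n. $$
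In particular, $\nu(e,n)=\exp(n^{2+o(1)})$ as $n$ tends to infinity through admissible values.
\end{Theorem}

\begin{Remark}
Since $\cB(e,n)$ is open in the Gieseker--Maruyama moduli space of semistable rank 2 sheaves with Chern classes $(e,n,0)$, the lower bound holds for that space too. Our upper bound only concerns the components that contain stable vector bundles.
\end{Remark}

\begin{Remark}
We have made no attempt to optimize the constant $10^{-8}$. The factor $\log n$ comes from Section \ref{sec:serre}, where we choose $O(n^2)$ monomials among $O(n^3)$, and then use equations of degree $n^{O(1)}$ in $O(n^2)$ variables. It would be interesting to decide whether $\log\nu(e,n)=O(n^2)$.
\end{Remark}

\end{document}
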